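\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Os}{\mathcal O_1}
\newcommand{\Err}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Fluctuation bounds for the Green function of the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that, in the Anderson model on $\Z^d$ with $d\geq2$, at every energy where the fractional moments of the Green function decay exponentially, $-\log|G(0,x)|$ lies within $|x|^{\frac12-\varepsilon}$ of a deterministic norm of $x$, with stretched exponential tails. Its variance is therefore smaller by a power than in one dimension, as the conjectured Kardar--Parisi--Zhang scaling of Anderson insulators requires. The localized eigenfunctions obey the same asymptotics. The proof is an induction on the scale which uses neither positivity of $G$ nor curvature of the norm.
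\end{abstract}
\maketitle

\section{Introduction}

The Anderson model describes a quantum particle in a disordered crystal by the operator
\[
(H\psi)(x):=\sum_{y\sim x}\psi(y)+V(x)\psi(x)\qquad\text{on }\ell^2(\Z^d)\,.
\]
We take the $V(x)$ independent and identically distributed, with a bounded density and a finite moment of some positive order. For $E\in\R$ and $\eta>0$, let $G_\eta$ be the kernel of $(H-E-i\eta)^{-1}$. We assume that $E$ lies in the \emph{localized regime}: for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:FM}
\sup_{0<\eta\leq1}\E\bigl[|G_\eta(x,y)|^\alpha\bigr]\leq Ce^{-c|x-y|}\qquad\text{for all }x,y\in\Z^d\,.
\end{equation}
This holds, for example, at all energies when the disorder is strong~\cite{AM,AW}. Under~\eqref{eq:FM}, $G_\eta$ converges in probability as $\eta\downarrow0$, and its limit is the \emph{Green function} $G$.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and assume~\eqref{eq:FM}. There exist a norm $\mu=\mu_E$ on $\R^d$ and constants $\varepsilon>0$ and $C<\infty$ such that, for every $x\in\Z^d\setminus\{0\}$ and $\lambda\geq1$,
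\[
\Pp\Bigl[\bigl|\log|G(0,x)|+\mu(x)\bigr|>C|x|^{\frac12-\varepsilon}\lambda^{1000d}\Bigr]\leq e^{-\lambda}\,.
\]
\end{theorem}

In particular, $\Var[\log|G(0,x)|]\leq C|x|^{1-2\varepsilon}$. For $d=1$ the variance is linear in $|x|$, and a central limit theorem holds~\cite{BL}. In higher dimensions, Nguyen, Spivak and Shklovskii~\cite{NSS} approximated $G$ by a signed sum over directed paths, and $\log|G|$ is now expected to fluctuate like the free energy of a directed polymer. For $d=2$, simulations of conductances and Green functions show a variance of order $|x|^{2/3}$ and Tracy--Widom statistics~\cite{PSO,SOP,IGGLM}. Theorem~\ref{thm:main} confirms that the fluctuation exponent is below $\frac12$ in every dimension $d\geq2$. It does not identify the exponent, and our $\varepsilon$ is very small. Binder, Goldstein and Voda~\cite{BGV} bounded the fluctuations of the Green function from below on strips; we know of no published sublinear upper bound on $\Z^d$.

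The closest upper bounds concern first-passage percolation. There, Benjamini, Kalai and Schramm~\cite{BKS} improved Kesten's linear variance bound~\cite{Kesten} by a logarithm, by averaging over translations. For rotationally invariant models, a power was gained by Basu, Sidoravicius and Sly~\cite{BSS} in the plane and by Armstrong and Bou-Rabee~\cite{AB} in all dimensions, in both cases by induction on the scale. A lattice version, in directions where the limit shape is smooth and curved, is announced in~\cite{AB}. We use three techniques of~\cite{AB}: an induction that controls the mean together with the tails, the dyadic chaining of Lemma~\ref{lem:chain}, and averaging over translations at a bounded ratio of scales. Two features of the Anderson model require other arguments. The paths contributing to $G$ interfere, so $G$ has no monotonicity in the potential or in the domain. Also, the norm $\mu$ is not known to be smooth or strictly convex.

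\subsection{Eigenfunctions}

Theorem~\ref{thm:main} also describes the eigenfunctions, from above and from below.

\begin{corollary}\label{cor:eigen}
Let $d\geq2$, and let~\eqref{eq:FM} hold uniformly for $E$ in a bounded interval. There exists $\varepsilon>0$ such that, almost surely, every eigenfunction $\psi$ of $H$ with eigenvalue $E$ in this interval satisfies $\log|\psi(x)|=-\mu_E(x)+O(|x|^{\frac12-\varepsilon})$ as $|x|\to\infty$.
\end{corollary}

\subsection{Proof overview}

Let $T:=-\log|G|$. Section~\ref{sec:prelim} shows that, up to negligible errors, $T$ is a geodesic metric which depends locally on $V$. In Section~\ref{sec:induction} we assume that $T(0,z)-\mu(z)$ is at most of order $Q(z)$ for every $z$, where $Q(z)$ is slightly smaller than $|z|^{1/2}$. The induction step improves this bound strictly at every distant point $x$. In place of curvature, we measure transverse displacements by the width of a cap of the dual unit ball. Directions with a large cap contain many nearly independent paths, and we make $Q(z)$ smaller there to pay for union bounds over them.

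\emph{Step 1 (Section~\ref{sec:uniform}).} By chaining, we make the hypothesis uniform in the endpoints. We then improve its far tails, using the near independence of distant regions.

\emph{Step 2 (Section~\ref{sec:gain}).} We show that the variance is a small multiple of $Q(x)^2$ at some point near $x$. Cut space into $K^j$ slabs, and let $\mathcal S_j$ be the corresponding Efron--Stein sum. Then $\mathcal S_j\geq2\mathcal S_{j-1}$, up to the part of the variance that is additive over the smaller slabs. This part is polynomially small in $K$, for two reasons. Sliding a large slab sideways hardly changes $T$, as a comparison with a slightly longer system shows. After averaging over the slides, a geodesic can rarely pass through places predicted by two nearby small slabs, because the two predictions are independent and spread out. Iterating over $J$ levels gains a factor $2^J$, while all the losses are polynomial in $J$.

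\emph{Step 3 (Section~\ref{sec:mean}).} We improve the bound on the mean by cutting a geodesic of twice the length into two families of arcs with equal displacements, a device of Burago~\cite{Burago}.

\subsection{Notation and conventions}

We write $X\leq Y+\Os(\theta)$ if $\E[\exp((X-Y)_+/\theta)]\leq2$, and $\|X\|_p$ for the $L^p$ norm of a random variable. Constants $c,C>0$ depend only on $d$, the law of $V(0)$, the constants in~\eqref{eq:FM} and a bound on $|E|$. They never depend on $\eta$ or on the parameters $J$, $A$ and $N_0$ of Section~\ref{sec:induction}. We fix $c_0:=1/(300d)$ and $b:=1000d$. For $u,v\in\R^d$, we put $T(u,v):=T(\lfloor u\rfloor,\lfloor v\rfloor)$ and $\overline T(u):=\E[T(0,u)]$.

\section{Preliminaries}\label{sec:prelim}

We establish the metric properties of $T$ and a first sublinear bound. Except when passing to the limit in Section~\ref{sec:induction}, we fix $\eta\in(0,1]$ and write $G$ for $G_\eta$. This kernel is symmetric, and hence so is $T$.

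\begin{lemma}\label{lem:metric}
For all $u,v,w\in\Z^d$,
\begin{align}
T(u,v)&\leq T(u,w)+T(w,v)+\Os(C)\,,\label{eq:triangle}\\
T(u,v)&\leq\Os(C)\qquad\text{if }|u-v|\leq1\,,\label{eq:neighbor}\\
c|u-v|&\leq T(u,v)+\Os(C)\,.\label{eq:decay}
\end{align}
\end{lemma}

\begin{proof}
The bound~\eqref{eq:decay} restates~\eqref{eq:FM}. For~\eqref{eq:triangle}, we may assume that $G(u,w)G(w,v)\neq0$. The rank-one perturbation formula gives
\[
\frac{G(u,v)}{G(u,w)G(w,v)}=\omega(a\omega+1)\,,\qquad\omega:=\frac1{G(w,w)}=V(w)-a'\,,
\]
where $a$ and $a'$ do not depend on $V(w)$. If the modulus of this ratio is at most $\theta$, then $|\omega|\leq2\theta$ or $|\omega+1/a|\leq2\theta$, according as $|a\omega|\leq\frac12$ or not. This has probability at most $C\theta$.

For~\eqref{eq:neighbor}, it suffices by~\eqref{eq:triangle} to treat $u\sim v$. Let $S$ consist of $u$, $v$ and their other neighbors $w_1,\ldots,w_k$. By the Schur complement formula, $G|_{S\times S}$ is the inverse of $V|_S+B$, where $B$ does not depend on $V|_S$ and $B(u,v)=1$. Up to bounded terms, the entries of $B$ are sums of boundedly many entries of the resolvent of $H|_{S^c}$. These have bounded moments of order $\frac12$, uniformly in $\eta$~\cite{AM,AW}. Hence $\log|\det(V|_S+B)|\leq\Os(C)$. The cofactor giving $G(u,v)$ is affine in each $V(w_j)$, and the coefficient of $\prod_jV(w_j)$ is $\pm1$. Factoring out one variable at a time, it equals $\pm\prod_j(V(w_j)-a_j)$, with $a_j$ independent of $V(w_j)$. So minus the logarithm of its modulus is at most $\Os(C)$.
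\end{proof}

It follows that $\overline T$ is subadditive up to a constant, and that
\begin{equation}\label{eq:crude}
|T(u,v)|+|T(0,u)-T(0,v)|\leq\Os\bigl(C(1+|u-v|)\bigr)\,.
\end{equation}
Hence $\mu(x):=\lim_{k\to\infty}\overline T(kx)/k$ is a norm, with $c|x|\leq\mu(x)\leq C|x|$ and $\overline T\geq\mu-C$.

Given a large length $n$, let $\kappa:=n^{1/(100d)}$. We call $V$ \emph{regular} if $|V(y)|\leq e^\kappa(1+|y|)^C$ for all $y$, and~\eqref{eq:triangle}--\eqref{eq:decay} hold with $\kappa$ in place of $\Os(C)$ for all points of $[-n^3,n^3]^d$. In~\eqref{eq:decay} we halve $c$ and let $v$ range over all of $\Z^d$. By a union bound, $V$ is irregular with probability at most $e^{-c\kappa}$. For regular $V$, we have $T(u,v)\leq C\kappa(1+|u-v|)$ in this cube. We write $T'$ for $T$ computed with a potential $V'$.

\begin{lemma}\label{lem:geo}
Let $V$ and $V'$ be regular, and let $|u|,|v|\leq n^2$.
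\begin{enumerate}
\item If $|u-v|\geq\kappa^3$, there is a piecewise linear path $\pi:[0,T(u,v)]\to\R^d$ from $u$ to $v$ with $\bigl|T(\pi_s,\pi_t)-|s-t|\bigr|\leq\kappa^3$ for all $s,t$. We call it a \emph{geodesic}.
\item If $T(u,y)+T'(y,v)\geq T(u,v)+\kappa^2$ whenever $|y|\leq n^3$ and $V(y)\neq V'(y)$, then $|T'(u,v)-T(u,v)|\leq1$. This holds, in particular, if $V=V'$ within distance $C(T(u,v)+\kappa^2)$ of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a midpoint. Let $\tau:=T(u,v)\geq C\kappa$, and let $\chi$ be the indicator of $\{w:T(u,w)\leq\tau/2\}$. This set lies in the cube and contains $u$ but not $v$. The identity $\chi G-G\chi=G(H\chi-\chi H)G$ gives
\[
|G(u,v)|\leq\sum_{w\sim w',\ \chi(w)\neq\chi(w')}|G(u,w)|\,|G(w',v)|\,.
\]
So one such pair has $T(u,w)+T(w',v)\leq\tau+\kappa$, and then $T(u,w)$ and $T(w,v)$ are at most $\tau/2+C\kappa$. If $\tau<C\kappa$, the same is true with $w=u$. Iterating, we define $\pi$ at dyadic times, so that consecutive points of generation $k$ satisfy $T\leq2^{-k}\tau+C\kappa$. We stop when $2^{-k}\tau\leq1$ and interpolate linearly; the last steps have length at most $C\kappa$. Since $k\leq C\log n$, the triangle inequality gives $T(\pi_s,\pi_t)\leq|s-t|+C\kappa^2$. Applying this before $s$ and after $t$ gives the lower bound.

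For (2), the resolvent identity bounds $|G(u,v)-G'(u,v)|$ by $\sum_y|G(u,y)|\,|V(y)-V'(y)|\,|G'(y,v)|$. The points with $|y|\leq n^3$ contribute at most $e^{C\kappa-\kappa^2}|G(u,v)|$. The others contribute at most $e^{-cn^3}$, while $|G(u,v)|\geq e^{-C\kappa n^2}$. The last claim follows from~\eqref{eq:decay}.
\end{proof}

We choose geodesics by a fixed measurable rule. We also use the theorem of Hobby and Rice~\cite{HR}, in this form: \emph{a piecewise linear path in $\R^d$ can be cut into at most $d+1$ arcs, which form two families with the same total displacement.}

\begin{lemma}\label{lem:apriori}
If $|x|\geq C$, then $\overline T(x)\leq\mu(x)+|x|^{1-c_0}$ and
\[
\Pp\bigl[|T(0,x)-\mu(x)|>|x|^{1-c_0}\bigr]\leq\exp(-|x|^{c_0})\,.
\]
\end{lemma}

\begin{proof}
Let $n:=|x|$, $F:=T(0,x)$ and $\ell:=n^{1-1/(2d)}$. Partition $\Z^d$ into blocks: the cubes of side $\ell$ meeting the ball of radius $\kappa^2n$, and the rest. Let $F^B$ be $F$ with the block $B$ resampled, and let $W^2:=\sum_B(F^B-F)_+^2$.

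Suppose that all these potentials are regular. Cut a geodesic into $m\leq C\kappa n/\ell$ arcs of duration between $\ell/2$ and $\ell$. Let $m_B$ count the arcs starting within distance $C\ell$ of $B$. Then $m_B\leq C\kappa$ and $\sum_Bm_B\leq Cm$, and Lemma~\ref{lem:geo} gives $F^B-F\leq Cm\kappa^3+C\kappa\ell m_B$. Hence $W\leq n^{1-1/(5d)}$. By~\eqref{eq:crude}, $\|W\|_p\leq2n^{1-1/(5d)}$ for $p\leq\kappa^{1/2}$.

We pass to the moments of $Y:=F-\E[F]$ as in~\cite{BBLM}. The Efron--Stein inequality gives $\|Y\|_2\leq\|W\|_2$ and, applied to $|Y|^{p/2}$,
\[
\|Y\|_p^p\leq\|Y\|_{p/2}^p+\tfrac14p^2\|W\|_p^2\bigl(\|Y\|_p+\|W\|_p\bigr)^{p-2}\,.
\]
Thus $\|Y\|_p\leq\max\{2p\|W\|_p,2^{1/p}\|Y\|_{p/2}\}$, and $\|Y\|_p\leq4p\|W\|_p$ when $p$ is a power of two. Taking $p$ of order $\kappa^{1/2}$ gives $\Pp[|Y|>n^{1-1/(6d)}]\leq\exp(-n^{c_0})$.

By this bound and a union bound, some regular $V$ satisfies $|T(u,v)-\overline T(v-u)|\leq n^{1-1/(7d)}$ for all $u,v$ in the ball of radius $\kappa^2n$. Apply the Hobby--Rice theorem to its geodesic from $0$ to $2x$, and use subadditivity in each family. This gives $2\overline T(x)\leq\overline T(2x)+Cn^{1-1/(7d)}$. Summing over the points $2^kx$ gives $\overline T(x)\leq\mu(x)+Cn^{1-1/(7d)}$, and the lemma follows.
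\end{proof}

\section{The induction}\label{sec:induction}

We first describe the convex geometry that replaces curvature; it is dual to that of Macbeath regions (see~\cite{BaLa}). Let $B^*$ be the unit ball of the norm dual to $\mu$. A vector $\xi\in B^*$ \emph{supports} $z$ if $\xi\cdot z=\mu(z)$. For $q>0$, define the \emph{cap}
\[
D(z,q):=\{\zeta\in B^*:\mu(z)-\zeta\cdot z\leq q\}\,.
\]
For a cap $D$, the \emph{width} and the \emph{excess} of $u\in\R^d$ are
\[
\|u\|_D:=\max_{\zeta,\zeta'\in D}(\zeta-\zeta')\cdot u\qquad\text{and}\qquad e_D(u):=\max_{\zeta\in D}\bigl(\mu(u)-\zeta\cdot u\bigr)\,.
\]
The width is a norm, the excess is sublinear, and $\|u\|_D\leq e_D(u)\leq2\mu(u)$. Note that $D\subseteq D(u,q)$ if and only if $e_D(u)\leq q$.

\begin{lemma}\label{lem:caps}
Let $D=D(z,q)$, let $\xi$ support $z$, and let $\bar\xi$ be the centroid of $D$.
\begin{enumerate}
\item $D(z,Rq)\subseteq\xi+R(D-\xi)$ for $R\geq1$. If $q\leq\mu(z)$, then $\mu(u)\leq\mu(z)\|u\|_D/q$ for all $u$.
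\item If $\|u\|_D<q$, then $e_D(z+u)\leq2q$ and $\mu(z+u)\leq\xi\cdot(z+u)+\|u\|_D$.
\item $\mu(u)\geq\bar\xi\cdot u+e_D(u)/(d+1)$ for all $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion follows from convexity, and we take $R=2\mu(z)/q$, for which $D(z,Rq)=B^*$. For (2), suppose that $z+u$ is supported by a vector outside $D$. The segment from $\xi$ to this vector contains a point $\zeta$ with $(\xi-\zeta)\cdot z=q$, and $(\zeta-\xi)\cdot(z+u)\geq0$. Then $\|u\|_D\geq q$, a contradiction. So $\mu(z+u)=\max_{\zeta\in D}\zeta\cdot(z+u)$, which gives both claims. For (3), the centroid of a convex body in $\R^d$ satisfies $\max_{\zeta\in D}\zeta\cdot u-\bar\xi\cdot u\geq\|u\|_D/(d+1)$.
\end{proof}

For $z\in\Z^d\setminus\{0\}$, let $\Err(z)$ be the least $q\geq1$ such that
\[
\overline T(z)\leq\mu(z)+q\qquad\text{and}\qquad\Pp\bigl[|T(0,z)-\mu(z)|>q\lambda^b\bigr]\leq e^{-\lambda}\quad\text{for all }\lambda\geq1\,.
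\]
By Lemma~\ref{lem:apriori}, and by~\eqref{eq:crude} for $\lambda\geq|z|^{c_0}$,
\begin{equation}\label{eq:start}
\Err(z)\leq C|z|^{1-c_0}\,.
\end{equation}
Let $J$ be a large multiple of $16$, and put
\[
K:=2^J\,,\qquad L:=J^{3b}\,,\qquad\gamma:=J^{-2}\,,\qquad\delta:=3d\gamma\,,\qquad\beta:=1-c_0/2\,.
\]
For $N_0\geq1$, let $\Phi(s)$ equal $s^{\frac12-2d\gamma}$ for $s\leq N_0$, and continue it as a multiple of $s^\beta$ for $s\geq N_0$. For $A\geq1$ and $z\in\R^d\setminus\{0\}$, let $Q(z)$ be the unique solution $q$ of
\[
q\,\bigl(\vol D(z,q)\bigr)^\gamma=A\,\Phi(\mu(z))\,.
\]
The \emph{induction hypothesis} is
\begin{equation}\label{eq:hyp}
\Err(z)\leq Q(z)\qquad\text{for all }z\in\Z^d\setminus\{0\}\,.
\end{equation}

\begin{proposition}[Induction step]\label{prop:step}
There exist $J$ and $n_0$ such that, for all $A,N_0\geq1$, \eqref{eq:hyp} implies $\Err(x)<Q(x)$ for every $x\in\Z^d$ with $\mu(x)\geq n_0$.
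\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prop:step}]
Fix $N_0$. By~\eqref{eq:start}, $\Err(z)(\vol D(z,\Err(z)))^\gamma/\Phi(\mu(z))$ tends to zero at infinity, so it attains its maximum $A$ at some $x$. If $A\geq1$, then~\eqref{eq:hyp} holds with equality at $x$, so $\mu(x)<n_0$. Hence $A$ is bounded independently of $N_0$ and $\eta$. We let $N_0\to\infty$. Since $\vol D(z,1)\geq c|z|^{-d}$ by Lemma~\ref{lem:caps}(1), we obtain $\Err(z)\leq C(J)|z|^{\frac12-d\gamma}$, uniformly in $\eta$.

The identity $G_\eta-G_{\eta'}=i(\eta-\eta')G_\eta G_{\eta'}$ and~\eqref{eq:FM} give $\E[|G_\eta(0,z)-G_{\eta'}(0,z)|^{\alpha/2}]\leq C|\eta-\eta'|^{\alpha/2}$, so $G_\eta$ converges in probability. The norms $\mu$ converge along a sequence $\eta\downarrow0$, and the tail bound passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
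Fix $y\in\Z^d$. The ratio $G_\eta(y,\cdot)/G_\eta(y,y)$ does not depend on $V(y)$. Let $Z$ be the set of energies in the interval at which it does not converge, as $\eta\downarrow0$, to a function with the stated asymptotics. Boundary values of the resolvent exist at almost every energy. So Theorem~\ref{thm:main}, with a smaller $\varepsilon$, the Borel--Cantelli lemma and Fubini's theorem show that $Z$ is almost surely Lebesgue-null. Since $Z$ does not depend on $V(y)$, spectral averaging~\cite{SW} shows that it is almost surely null for the spectral measure of $\delta_y$. The spectrum in the interval is almost surely pure point~\cite{AM} and simple~\cite{Simon}. If $\psi(y)\neq0$, then the eigenvalue of $\psi$ is an atom of this measure, and the ratio converges there to $\psi/\psi(y)$.
\end{proof}

It remains to prove Proposition~\ref{prop:step}. We assume~\eqref{eq:hyp}, with $J$ large, and fix $x\in\R^d$. We write
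\[
n:=\mu(x)\,,\qquad Q:=Q(x)\,,\qquad D:=D(x,Q)\,,\qquad\Delta(s):=\overline T(sx)-sn\,,
\]
and let $\xi$ support $x$. We assume that $x$ is \emph{admissible}: $n$ is large, depending only on $J$, and $Q\leq n^\beta$. Since $A\geq1$, we also have $Q\geq n^{1/3}$. Regularity now refers to this $n$.

Let $0<t\leq1$ and $R,N\geq1$. If $|z|\leq Ctn$ and $\vol D(z,RQ)\geq cN\vol D$, then
\begin{equation}\label{eq:compare}
Q(z)\leq CQ\,t^{\frac12}(R/t)^\delta N^{-\gamma/2}\,.
\end{equation}
Indeed, by Lemma~\ref{lem:caps}(1), the ratio $\theta:=Q(z)/Q$ satisfies $\theta\min\{1,\theta/R\}^{d\gamma}N^\gamma\leq Ct^{\frac12-2d\gamma}$. The volume condition holds with $N=1$ whenever $e_D(z)\leq RQ$. In particular,
\begin{equation}\label{eq:ray}
\|T(0,sx)-sn\|_4\leq CQ\qquad\text{and}\qquad-C\leq\Delta(s)\leq CQ\qquad\text{for }s\in[\tfrac12,3]\,.
\end{equation}

\section{Uniform bounds and tails}\label{sec:uniform}

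We now extend~\eqref{eq:hyp} to many pairs of points at once. Throughout, all points lie within distance $C_0n$ of the origin, and a pair $(u,v)$ is \emph{of scale $t$} if $|v-u|\leq C_0tn$. Here $C_0$ is a constant large enough for all the pairs used below. Let $\mathcal N(\theta)$ be a maximal $\theta Q$-separated set for $\|\cdot\|_D$. It has at most $(CR/\theta)^d$ points of width at most $RQ$, for $R\geq\theta$. For $R\geq e_D(z)/Q$, let $N(z,R)$ be the least power of two $N\geq1$ with $\|\cdot\|_{D(z,RQ)}\leq N\|\cdot\|_D$.

\begin{lemma}\label{lem:chain}
Let $t\in[n^{-1/2},1]$ and $\lambda\geq1$. Outside an event of probability $e^{-\lambda}$, the following holds if $V$ is regular. For every pair $(u,v)$ of scale $t$ and every power of two $R\geq1+(\|u\|_D+e_D(v-u))/Q$, with $N:=N(v-u,R)$,
\[
|T(u,v)-\mu(v-u)|\leq CQ\,t^{\frac12}(R/t)^\delta N^{-\gamma/2}\bigl(\lambda+\log(RN/t)\bigr)^b+CtQ+\kappa^2\,.
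\]
\end{lemma}

\begin{proof}
Let $z:=v-u$ and $D':=D(z,RQ)\supseteq D$, and let $\xi'$ support $z$. In some direction, $D'$ is at least $N/2$ times as wide as $D$. Putting $D$ in John's position shows that $\vol D'\geq cN\vol D$.

For $k\geq2$, let $u_k^\pm$ and $v_k^\pm$ be points of $\mathcal N(2^{-k}t/(100N))$ nearest to $u\pm2^{-k}z$ and $v\pm2^{-k}z$. We stop when $2^{-k}tn\leq1$; by Lemma~\ref{lem:caps}(1), the last points are within distance $C$ of $u$ and $v$. We bound $T(u,v)$ from above by the triangle inequality along
\[
u,\ldots,u_3^+,u_2^+,v_2^-,v_3^-,\ldots,v\,,
\]
and from below by the triangle inequality for $T(u_2^-,v_2^+)$ along $u_2^-,u_3^-,\ldots,u,v,\ldots,v_3^+,v_2^+$. The errors in these inequalities, and the steps ending at $u$ or $v$, contribute at most $\kappa^2/2$.

Each pair of net points used has a displacement $z'=\theta z+e$ of length at most $C\theta tn$, where $\theta$ is $\frac12$, $\frac32$ or $2^{-k-1}$, and $\|e\|_{D'}\leq\theta tQ/10$. By Lemma~\ref{lem:caps}(2),
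\[
0\leq\mu(z')-\xi'\cdot z'\leq\theta tQ\qquad\text{and}\qquad e_{D'}(z')\leq3RQ\,.
\]
So, after rounding to the lattice, $D(z',4RQ)\supseteq D'$. By~\eqref{eq:hyp} and~\eqref{eq:compare}, a pair of generation $k$ has $\Err\leq CQ(2^{-k}t)^{1/2}(2^kR/t)^\delta N^{-\gamma/2}$. For given $R$, $N$ and $k$, at most $(CRN2^k/t)^{2d}$ pairs can occur. We apply the tail bound to each of them at the level $\lambda+C\log(RN2^k/t)$, and take a union bound. The resulting errors are summable in $k$, and the terms $\xi'\cdot z'$ add up to $\mu(z)$.
\end{proof}

Let $\Lambda:=K^{10J}$. We call $V$ \emph{good} if it is regular and, for every $t\in[K^{-J},1]$ and every pair of scale $t$ with $\min\{\|u\|_D,\|v\|_D\}\leq\Lambda Q$,
\begin{equation}\label{eq:good}
|T(u,v)-\mu(v-u)|\leq LQt^{\frac12}+e_D(v-u)/\Lambda\,.
\end{equation}
Then
\begin{equation}\label{eq:pgood}
\Pp[V\text{ is not good}]\leq K^{-100J}\,.
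\end{equation}
To see this, apply Lemma~\ref{lem:chain} with $\lambda=100J^2$ and dyadic $t$. Since $t^{-\delta}\leq C$ and $N^{-\gamma/2}\log^bN\leq CJ^{2b}$, its bound is at most $CJ^{2b}Qt^{1/2}R^{2\delta}$. If $e_D(v-u)\leq\Lambda^2Q$, we can take $R^{2\delta}\leq C$. Otherwise, we can take $R\leq Ce_D(v-u)/Q$, and the last term of~\eqref{eq:good} dominates.

\begin{lemma}\label{lem:tube}
Let $V$ be good and $s\in[\frac12,3]$. If $u$ precedes $v$ on a geodesic from $0$ to $sx$, then $|u|\leq Cn$ and $e_D(u)+e_D(v-u)\leq CLQ$.
\end{lemma}

\begin{proof}
Let $\bar\xi$ be the centroid of $D$. By~\eqref{eq:good}, $T(0,sx)\leq\bar\xi\cdot sx+CLQ$, so $|u|\leq Cn$ by~\eqref{eq:decay}. By~\eqref{eq:good} and Lemma~\ref{lem:caps}(3), $T(w,w')\geq\bar\xi\cdot(w'-w)+c\,e_D(w'-w)-CLQ$ if $w$ or $w'$ has width at most $\Lambda Q$. Summing this over $(0,u)$ and $(u,sx)$ gives $e_D(u)\leq CLQ$. We may then sum it over $(0,u)$, $(u,v)$ and $(v,sx)$.
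\end{proof}

The next lemma improves the far tails. Its threshold must not depend on $J$, so its proof avoids~\eqref{eq:good}.

\begin{lemma}\label{lem:tails}
There is a constant $\lambda_1$ such that $\Pp[|T(0,x)-n|>\frac12Q\lambda^b]\leq e^{-\lambda}$ for all $\lambda\geq\lambda_1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori} and~\eqref{eq:crude}, we may assume that $Q\lambda^b\leq Cn^{1-c_0}$, so that $\lambda\leq n^{1/b}$. Let $M:=\lceil\lambda^{1/2}\rceil$, $t:=1/M$ and $\ell:=tn$, and let $\bar\xi$ be the centroid of $D$. We consider the $M$ variables $T((i-1)tx,itx)-\ell$ and, for $|v-u|\leq\ell$, the variables
\[
X(u,v):=\bar\xi\cdot(v-u)+\frac{\|v-u\|_D-M^{-2}\|u\|_D}{2d+2}-T(u,v)\,.
\]
We call all of them \emph{defects}, and attach each to the first point of its pair.

\emph{Step 1.} We show that, for $\sigma\in[\lambda^{1/2},2\lambda]$, all defects are at most $QM^{-1/3}\sigma^b$, except with probability $Ce^{-\sigma}$. For the first kind, this follows from~\eqref{eq:hyp} and~\eqref{eq:compare}. For the second, choose $u^*,v^*\in\mathcal N(t/2)$ nearest to $u-tx$ and $v+tx$, so that
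\[
T(u,v)\geq T(u^*,v^*)-T(u^*,u)-T(v,v^*)-2\kappa\,.
\]
The last two pairs have displacements $z=tx+e$ with $\|e\|_D\leq tQ/2$, so $e_D(z)\leq2tQ$. If $\zeta\in D(z,RQ)$ and $a:=(\xi-\zeta)\cdot x>Q$, then Lemma~\ref{lem:caps}(1) gives $|(\xi-\zeta)\cdot e|\leq at/2$, and hence $a\leq2RQ/t$. So $N(z,R)\leq CR/t$. We apply Lemma~\ref{lem:chain} to these two pairs. To the first pair we apply~\eqref{eq:hyp}, \eqref{eq:compare}, a union bound over the net, and Lemma~\ref{lem:caps}(3). With $R:=1+(\|u\|_D+e_D(v^*-u^*))/Q$, this gives
\[
X(u,v)\leq CQt^{\frac12}(R/t)^\delta\bigl(\sigma+\log(R/t)\bigr)^b-cQ(R-1)M^{-2}\,.
\]
If $R>\lambda^{2b}$, this is negative. Otherwise $(R/t)^\delta\leq M^{1/12}$ and $\log(R/t)\leq\sigma$, which proves the claim for $\lambda$ large.

\emph{Step 2.} Let $k:=\lceil M^{1/4}\rceil$ and $\theta:=QM^{-1/3}(4\lambda/k)^b\leq\ell$. Tile the ball of radius $C_0n$ by $CM^d$ cubes of side $\ell$, and call a cube \emph{bad} if it carries a defect larger than $\theta+1$. Given $k$ cubes at mutual distances at least $C\ell$, construct $k$ independent potentials, each with the law of $V$ and equal to $V$ on a large neighborhood of one cube. Suppose that these potentials and $V$ are regular. If the cubes are bad, then each of the $k$ potentials has a defect larger than $\theta$, by Lemma~\ref{lem:geo}(2). Here we use that $X(u,v)>0$ implies $T(u,v)\leq C\ell$; for defects of the first kind we exchange the roles of the two potentials. By Step~1, the probability of more than $Ck$ bad cubes is therefore at most
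\[
(CM^d)^k\bigl((Ce^{-4\lambda/k})^k+(k+1)e^{-c\kappa}\bigr)\leq e^{-2\lambda}\,.
\]

\emph{Step 3.} Up to an error $M\kappa$, the sum of the defects of the first kind bounds $T(0,x)-n$ from above. If instead $T(0,x)\leq n$, let $u_0:=0$, and let $u_{i+1}$ be the last point of a geodesic to $x$ within distance $\ell$ of $u_i$. There are at most $CM\leq M^2$ steps, and their starting points are $\ell$-separated. Since $\|u_i\|_D\leq\sum_j\|u_{j+1}-u_j\|_D$, we have $n-T(0,x)\leq Q+\sum_iX(u_i,u_{i+1})+CM\kappa^3$. In both cases each cube carries at most $C$ of the defects used. By Step~1 with $\sigma=2\lambda$ and Step~2, with probability at least $1-Ce^{-2\lambda}$,
\[
|T(0,x)-n|\leq CQ+CQM^{-1/3}\bigl(k\lambda^b+M(\lambda/k)^b\bigr)\,.
\]
This is at most $Q\lambda^b/2$ if $\lambda$ is large.
\end{proof}

\section{A gain of variance}\label{sec:gain}

This section proves the main estimate.

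\begin{proposition}[The gain]\label{prop:gain}
There exists $s\in[1,1+K^{-1/2}]$ with $\Var[T(0,sx)]\leq K^{-1/20}Q^2$.
\end{proposition}

For $s$ in this interval, let $y:=\lfloor sx\rfloor$ and $F=F(V):=T(0,y)$. Choose $\nu\in\Z^d$ with $|\nu|\leq C$, so close in direction to $\xi$ that $\nu\cdot z\geq c|z|$ whenever $\xi\cdot z\geq\mu(z)/2$. For $1\leq j\leq J$, the \emph{slabs of level $j$} are the sets
\[
\bigl\{w\in\Z^d:(i-1)K^{-j}\nu\cdot y\leq\nu\cdot w<iK^{-j}\nu\cdot y\bigr\}\,,\qquad1\leq i\leq K^j\,,
\]
with the first and the last extended to half-spaces. At level $j$, we write
\[
m:=K^j\,,\qquad t:=1/m\,,\qquad\ell:=tn\,,\qquad q:=Qt^{\frac12}\,,\qquad D_j:=D(tx,q)\supseteq D\,.
\]
Since $d\geq2$, there is a nonzero lattice vector of bounded length orthogonal to $\nu$. Some integer multiple $r$ of it satisfies $q/2\leq\|r\|_{D_j}\leq q$. By the Hahn--Banach theorem, there is a linear function $\varphi$ with $\varphi(r)=1$ and $|\varphi|\leq2\|\cdot\|_{D_j}/q$. It serves as a transverse coordinate.

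The first lemma locates the part of a slab that matters for $F$.

\begin{lemma}\label{lem:resample}
To each good $V$ and each slab $S$ of level $j$, one can attach $Y_S\in\R$ and $k_S\geq0$ such that:
\begin{enumerate}
\item $|Y_S|+\sum_{S'}k_{S'}\leq CLm$, and $|Y_S-Y_{S'}|\leq k_S+k_{S'}$ for consecutive slabs $S$ and $S'$.
\item If $V'$ is good and differs from $V$ only on $B\subseteq S$, then $F(V')\leq F(V)+CLq$. If moreover $|\varphi-Y_S|>k_S$ on $B$, then $F(V')\leq F(V)+Cm\kappa^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut a geodesic into $m$ arcs of equal duration, with endpoints $0=u_0,u_1,\ldots,u_m=y$, rounded to the lattice. Then $|F-\sum_iT(u_{i-1},u_i)|\leq Cm\kappa^3$. By Lemma~\ref{lem:tube} and~\eqref{eq:good}, and since $LQ$ is much smaller than $\ell$,
\begin{equation}\label{eq:arcs}
|T(u_{i-1},u_i)-\mu(u_i-u_{i-1})|\leq CLq\qquad\text{and}\qquad c\ell\leq\nu\cdot(u_i-u_{i-1})\leq C\ell\,.
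\end{equation}
Call the $i$th arc \emph{adjacent} to $S$ if $\nu\cdot u_{i-1}$ is within $C\ell$ of $\nu\cdot S$. The arcs adjacent to $S$ are consecutive, there are at most $C$ of them, and each arc is adjacent to at most $C$ slabs. For the other arcs, $T'\leq T+1$ by Lemma~\ref{lem:geo}(2). For the adjacent ones, $T'\leq T+CLq$, by~\eqref{eq:good} for $V'$. This proves the first claim in (2).

Let $\bar\xi$ be the centroid of $D_j$. By~\eqref{eq:good}, Lemma~\ref{lem:caps}(3) and $e_D\leq e_{D_j}$, every pair of scale $t$ with one endpoint among the $u_i$ satisfies
\begin{equation}\label{eq:penalty}
T(u,v)\geq\bar\xi\cdot(v-u)+cq|\varphi(v-u)|-CLq\,,
\end{equation}
and the same holds for $T'$. Let $a_i:=\bigl(T(u_{i-1},u_i)-\bar\xi\cdot(u_i-u_{i-1})\bigr)/q+CL$, with $C$ so large that $a_i\geq L+c|\varphi(u_i-u_{i-1})|$. Since $e_{D_j}(y)\leq2mq$, we have $\sum_ia_i\leq CLm$. If $|\varphi(w-u_{i-1})|\geq Ca_i$, then
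\[
T(u_{i-1},w)+T'(w,u_i)\geq T(u_{i-1},u_i)+\kappa^2\,.
\]
This follows from~\eqref{eq:penalty} if $|w-u_{i-1}|\leq C\ell$, and from~\eqref{eq:decay} otherwise. Let $Y_S$ be the value of $\varphi$ at the start of the first arc adjacent to $S$. Let $k_S$ be a large multiple of the sum of the $a_i$ over the adjacent arcs. Then Lemma~\ref{lem:geo}(2) gives the second claim in (2). Consecutive slabs have a common adjacent arc, which gives (1).
\end{proof}

If $V$ is not good, we put $Y_S=k_S=0$. For a slab $I$, let $\mathcal F_I$ be the $\sigma$-algebra generated by $V$ outside $I$. By Lemma~\ref{lem:resample}, \eqref{eq:ray} and~\eqref{eq:pgood},
\begin{equation}\label{eq:oneslab}
\E\bigl[\Var[F\mid\mathcal F_S]\bigr]\leq CL^2q^2\qquad\text{for every slab $S$ of level }j\,.
\end{equation}

Now let $j\geq2$, and let $I$ be an \emph{inner} slab of level $j-1$, that is, neither the first nor the last. Put $\rho:=K^{1/16}$ and $M:=\rho^4$. For an integer $0\leq\tau<M$, let $V_\tau(w):=V(w+\tau r)$ for $w\in I$, and $V_\tau:=V$ elsewhere. Given $\mathcal F_I$, each $V_\tau$ has the law of $V$. Let $\overline F_I:=M^{-1}\sum_\tau F(V_\tau)$.

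A geodesic need not be able to follow the slide by $\tau r$ cheaply, because $\mu$ may have corners. We create room for the slide by lengthening the system.

\begin{lemma}\label{lem:slide}
The average of $\E[(\overline F_I-F)^2]$ over $s\in[1,1+K^{-1/2}]$ is at most $CL^2K^{1/2}Mq^2$.
\end{lemma}

\begin{proof}
Let $z:=\lfloor2Mtx\rfloor$. Define $\widetilde V$ by leaving $V$ in place before $I$, translating $V|_I$ by $z$, translating the part after $I$ by $2z$, and filling the two gaps independently. Then $\widetilde V$ has the law of $V$. Let $\widetilde F$ be $T(0,y+2z)$ computed with $\widetilde V$.

Fix $\tau$, and suppose that $V_\tau$, $\widetilde V$ and the translates of $\widetilde V$ by $-z-\tau r$ and $-2z$ are good. Take the points $u_i$ of the previous proof for $V_\tau$. Translate them by $0$, $z+\tau r$ or $2z$, according as they lie before, in or after $I$. For an arc farther than $C\ell$ from both faces of $I$, the potential moves with the arc, so its value changes by at most $1$. By~\eqref{eq:arcs}, at most $C$ arcs remain. One of their displacements increases by $z+\tau r$, one increases by $z-\tau r$, and the others are unchanged. Lemma~\ref{lem:caps}(2), applied to $tx\pm\tau r/(2M)$, gives
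\[
\mu(z\pm\tau r)\leq\xi\cdot(z\pm\tau r)+CMq\qquad\text{and}\qquad e_D(z\pm\tau r)\leq CMq\,.
\]
We bound the new values of the remaining arcs by~\eqref{eq:good} at the scale $Mt$, and compare with~\eqref{eq:arcs}. This gives
\[
Z_\tau:=F(V_\tau)+2\xi\cdot z-\widetilde F\geq-CLMq\,.
\]
On the other hand, $\E[Z_\tau]\leq\Delta(s)-\Delta(s+4Mt)+C$. With~\eqref{eq:ray} and~\eqref{eq:pgood}, we obtain
\[
\E[|Z_\tau|]\leq\Delta(s)-\Delta(s+4Mt)+CLMq\,.
\]
By~\eqref{eq:ray}, the average over $s$ of $\Delta(s)-\Delta(s+4Mt)$ is at most $CMtK^{1/2}Q\leq CMq$, since $t\leq K^{-2}$. As $F(V_\tau)-F=Z_\tau-Z_0$, the average of $\E[|F(V_\tau)-F|]$ is at most $CLMq$. Finally, Lemma~\ref{lem:resample} at level $j-1$ gives $|F(V_\tau)-F|\leq CLK^{1/2}q$ when both potentials are good. We multiply these two bounds and use~\eqref{eq:ray} and~\eqref{eq:pgood} once more.
\end{proof}

For a slab $S\subseteq I$ of level $j$, let $P_Sf:=\E[f\mid\mathcal F_I,V|_S]-\E[f\mid\mathcal F_I]$. These are mutually orthogonal projections. We next show that they capture little of $\overline F_I$.

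\begin{lemma}\label{lem:additive}
For every $s$, we have $\sum_{I\text{ inner}}\sum_{S\subseteq I}\E[(P_S\overline F_I)^2]\leq CL^3Q^2/\rho$.
\end{lemma}

\begin{proof}
Fix $I$. Let $\tau$ be uniform in $\{0,\ldots,M-1\}$ and independent of $V$, and put $Y_S^*:=Y_S(V_\tau)+\tau$ and $k_S^*:=k_S(V_\tau)$. Given $\mathcal F_I$, the potential $V_\tau$ is independent of $\tau$. Hence
\begin{equation}\label{eq:spread}
\Pp\bigl[Y_S^*\in[a,a+a']\bigm|\mathcal F_I\bigr]\leq(1+a')/M\qquad\text{for all }a\in\R,\ a'\geq0\,.
\end{equation}

\emph{Step 1.} We bound $P_S\overline F_I$ by the probability that $S$ predicts $Y_S^*$. Partition $S$ into the blocks $\{h\rho\leq\varphi<(h+1)\rho\}$, for integers $|h|\leq m^2$, and the two remaining parts. Call a block \emph{near} if its range of $\varphi$ comes within $k_S^*$ of $Y_S^*$. By Lemma~\ref{lem:resample}(1), the two remaining parts are never near. By Lemma~\ref{lem:resample}(2), \eqref{eq:ray} and~\eqref{eq:pgood}, resampling $V$ on a block $B$ increases $F(V_\tau)$ by at most $CLq\mathbf 1_{\{B\text{ is near}\}}$, plus an error of $L^2$ norm at most $q/m^2$. The Efron--Stein inequality over the blocks, given $\mathcal F_I$, therefore yields
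\[
\E[(P_S\overline F_I)^2]\leq CL^2q^2\sum_B\E\Bigl[\Pp\bigl[B\text{ is near}\bigm|\mathcal F_I,V|_S\bigr]^2\Bigr]+Cq^2/m^2\,.
\]
Define $(Y_S',k_S')$ like $(Y_S^*,k_S^*)$, but with fresh copies of $\tau$ and of $V|_{I\setminus S}$, taken independently for different $S$. The sum over $B$ is the expected number of blocks that are near for both pairs. If $k_S^*$ or $k_S'$ exceeds $\rho$, this number is at most $C(k_S^*+k_S')/\rho$. Otherwise it is at most $C$, and it vanishes off the event $U_S:=\{|Y_S^*-Y_S'|\leq3\rho\}$. Thus
\[
\E[(P_S\overline F_I)^2]\leq CL^2q^2\bigl(\Pp[U_S]+(1+\E[k_S])/\rho\bigr)\,.
\]

\emph{Step 2.} We bound the sum of the $\Pp[U_S]$ over a group of $\rho$ consecutive slabs in $I$. Suppose that $\sum_Sk_S^*\leq\rho^2$ in this group. By Lemma~\ref{lem:resample}(1), if $U_S$ and $U_{S'}$ both occur, then $|Y_S'-Y_{S'}'|\leq8\rho^2$. For $S\neq S'$, the variables $Y_S'$ and $Y_{S'}'$ are independent given $\mathcal F_I$. So~\eqref{eq:spread} bounds the probability of this inequality by $C\rho^2/M$. The number of events that occur is at most one plus the number of pairs that occur. Hence
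\[
\sum_S\Pp[U_S]\leq\rho\,\Pp\Bigl[\sum_Sk_S^*>\rho^2\Bigr]+1+\frac{C\rho^4}M\leq\frac1\rho\sum_S\E[k_S]+C\,.
\]
There are at most $m/\rho$ groups in all, and the $\E[k_S]$ sum to at most $CLm$. Since $mq^2=Q^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Let $\mathcal S_j$ be the average over $s$ of $\sum_S\E[\Var[F\mid\mathcal F_S]]$, where $S$ ranges over the slabs of level $j$. Given $\mathcal F_I$, expand $F$ in its Hoeffding decomposition over the slabs $S\subseteq I$. A component involving $k$ slabs is counted $k$ times in the sum over $S$, so
\[
2\,\E\bigl[\Var[F\mid\mathcal F_I]\bigr]\leq\sum_{S\subseteq I}\E\bigl[\Var[F\mid\mathcal F_S]\bigr]+\sum_{S\subseteq I}\E[(P_SF)^2]\,.
\]
For inner $I$, the last sum is at most $2\E[(\overline F_I-F)^2]+2\sum_S\E[(P_S\overline F_I)^2]$. For the other two, it is at most $CL^2Kq^2\leq CL^2Q^2/K$, by~\eqref{eq:oneslab}. We sum over the $m/K$ slabs $I$ and use Lemmas~\ref{lem:slide} and~\ref{lem:additive}. Since $M=K^{1/4}$, this gives
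\[
2\mathcal S_{j-1}\leq\mathcal S_j+CL^3K^{-1/16}Q^2\qquad\text{for }2\leq j\leq J\,.
\]
By~\eqref{eq:oneslab}, $\mathcal S_J\leq CL^2Q^2$. Hence $\mathcal S_1\leq CL^3(2^{-J}+K^{-1/16})Q^2\leq K^{-1/20}Q^2$ for $J$ large. By the Efron--Stein inequality, $\mathcal S_1$ bounds the average of $\Var[F]$ over $s$.
\end{proof}

\section{The mean and the induction step}\label{sec:mean}

Let $x\in\Z^d$ be as in Proposition~\ref{prop:step}. By~\eqref{eq:start}, we may assume that $Q\leq Cn^{1-c_0}$, so that $x$ is admissible. Let $h:=L^{-4}$. Every $z$ with $hn\leq\mu(z)\leq Cn$ and $e_D(z)\leq CLQ$ has $Q(z)\leq CQ$, by~\eqref{eq:compare}, and is admissible too. Proposition~\ref{prop:gain}, applied to $z$, gives $s_z\in[1,1+K^{-1/2}]$ with
\begin{equation}\label{eq:smallvar}
\Var[T(0,s_zz)]\leq CK^{-1/20}Q^2\,.
\end{equation}
Call a vector \emph{short} if it has the form $z=ahx+e$, with $\frac12\leq a\leq C$ and $\|e\|_D\leq ahQ/2$. By Lemma~\ref{lem:caps}(2), \eqref{eq:compare} and~\eqref{eq:good}, a short vector satisfies
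\begin{equation}\label{eq:short}
\overline T(z)\leq\xi\cdot z+CQ/L\qquad\text{and}\qquad T(u,u+z)\leq\xi\cdot z+CQ/L\,,
\end{equation}
the latter when $V$ is good and $\|u\|_D\leq CLQ$.

\begin{lemma}[Nonrandom fluctuations]\label{lem:mean}
For every $s\in[1-h,1]$, we have $\Delta(s)\leq2^{-c_0/4}Q$.
\end{lemma}

\begin{proof}
Consider the pairs $u^*,v^*\in\mathcal N(h/4)$ such that $\|u^*\|_D\leq CLQ$ and $z:=v^*-u^*$ is as above. Their number is at most $L^C$. By~\eqref{eq:smallvar}, \eqref{eq:crude} and Chebyshev's inequality, with probability at least $1-K^{-1/40}$, the potential is good and all these pairs satisfy
\begin{equation}\label{eq:net}
T(u^*,u^*+s_zz)\geq\overline T(s_zz)-Q/L\,.
\end{equation}

On this event, let $s':=2s-8(d+1)h$, and apply the Hobby--Rice theorem to a geodesic from $0$ to $s'x$. We get two families of at most $d+1$ arcs, each with total displacement $s'x/2$. For an arc from $u$ to $v$, choose $u^*,v^*\in\mathcal N(h/4)$ nearest to $u-hx$ and $v+hx$. By Lemmas~\ref{lem:tube} and~\ref{lem:caps}(1), $z:=v^*-u^*$ satisfies $e_D(z)\leq CLQ$ and $\xi\cdot z\geq hn$, so~\eqref{eq:net} applies. Since $CLK^{-1/2}\leq h/4$, both $u-u^*$ and $u^*+s_zz-v$ are short. Hence, by the triangle inequality and~\eqref{eq:short},
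\[
T(u,v)-\xi\cdot(v-u)\geq\overline T(s_zz)-\xi\cdot s_zz-CQ/L\,.
\]
Let $Z$ be the sum of the vectors $s_zz$ over a family of $k$ arcs. Then $sx-Z=(4d+4-2k)hx+e$, with $\|e\|_D\leq khQ$, so $sx-Z$ is short. By~\eqref{eq:short} and the subadditivity of $\overline T$, the right sides of the last display sum over the family to at least $\Delta(s)-CQ/L$. Adding the two families gives $T(0,s'x)-s'n\geq2\Delta(s)-CQ/L$. We take expectations, using~\eqref{eq:ray} off the event, and obtain
\[
2\Delta(s)\leq\Delta(s')+CQ/L\,.
\]

The point $y:=\lfloor s'x\rfloor$ satisfies $\mu(y)\leq2n$ and $D(y,Q)\supseteq D(x,Q/2)$. The latter cap has volume at least $2^{-d}\vol D$, and $\Phi(2n)\leq2^\beta\Phi(n)$. Hence $Q(y)\leq2^{\beta+d\gamma}Q$, and~\eqref{eq:hyp} gives $\Delta(s)\leq(2^{-c_0/2+d\gamma}+C/L)Q$. For $J$ large, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
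Applying~\eqref{eq:smallvar} to $(1\mp h)x$ gives $s_-\in[1-h,1-h/2]$ and $s_+\in[1+h,1+2h]$ such that $T(0,s_\pm x)$ have variance at most $CK^{-1/20}Q^2$. The vectors $(1-s_-)x$ and $(s_+-1)x$ are short. So the triangle inequality, \eqref{eq:short} and Chebyshev's inequality show that, with probability at least $1-K^{-1/40}$,
\[
\Delta(s_+)-CQ/L\leq T(0,x)-n\leq\Delta(s_-)+CQ/L\,.
\]
We have $\Delta(s_+)\geq-C$, and Lemma~\ref{lem:mean} bounds $\Delta(s_-)$. Since $\lambda_1$ does not depend on $J$, we may fix $J$ so large that
\[
\Pp\bigl[|T(0,x)-n|>2^{-c_0/8}Q\bigr]\leq K^{-1/40}\leq e^{-\lambda_1}\,.
\]
This gives the tail bound in the definition of $\Err(x)$, with $q=2^{-c_0/8}Q$, for $1\leq\lambda\leq\lambda_1$. Lemma~\ref{lem:tails} gives it for $\lambda\geq\lambda_1$, and Lemma~\ref{lem:mean} with $s=1$ bounds the mean. Thus $\Err(x)\leq2^{-c_0/8}Q$. Every lower bound imposed on $n$ was independent of $A$, $N_0$ and $\eta$.
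\end{proof}

\end{document}
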